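\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ii}{{\rm i}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\gV}{\mathsf{V}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Minimal surfaces without symmetry]{Gluing Scherk towers in the
three-sphere:\\ Minimal surfaces without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the round three-sphere contains closed embedded minimal surfaces
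whose symmetry group is trivial. They exist in every sufficiently large genus
$g$, and their number grows at least like $g^5$.

The surfaces are obtained from three Clifford tori by replacing the six
intersection circles with Scherk towers of unrelated periods. Each tower can
slide along its circle at almost no cost, so the phases of the towers have to
be balanced, as in the work of Chen and Traizet on triply periodic surfaces.
The union of the tori is also degenerate, since each torus can be moved alone.
We show that the towers themselves remove this degeneracy.
\end{abstract}

\maketitle

\section{Background}

The first closed embedded minimal surfaces of genus at least two in the round
sphere $\Sp^3$ were found by Lawson~\cite{Law}. Many others have been produced
since, by reflecting solutions of Plateau problems~\cite{KPS,CS,BWW,KW23}, by
gluing~\cite{KY,KW22}, by min-max methods~\cite{Ket16,Ket22}, and by optimizing
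eigenvalues~\cite{KKMS}. Ketover~\cite{Ket22} proved that the number of
examples of genus $g$ tends to infinity with $g$. Karpukhin, Kusner, McGrath
and Stern~\cite{KKMS} gave a linear lower bound.

Each of these constructions takes place in a class of surfaces invariant under
a non-trivial group. In genus $0$ and $1$ symmetry is forced, as the only
examples are the great sphere and the Clifford torus~\cite{Alm,Bre}. One is
led to ask:

\begin{center}
\emph{Does every closed embedded minimal surface of $\Sp^3$ have a symmetry?}
\end{center}

For complete embedded minimal surfaces of finite total curvature in $\R^3$,
Traizet~\cite{Tra02} showed that the answer is no. To our knowledge the
question has remained open in $\Sp^3$. We answer it here. By the
\emph{symmetry group} of a surface we mean its stabilizer in $O(4)$.

\begin{theorem}\label{thm:intro}
There are constants $c>0$ and $g_0$ such that, for every $g\ge g_0$, the round
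sphere $\Sp^3$ contains at least $c\,g^5$ pairwise non-congruent closed
connected embedded minimal surfaces of genus $g$ with trivial symmetry group.
\end{theorem}

See Theorem~\ref{thm:main} for a more precise statement. We start from three
Clifford tori that meet orthogonally along six great circles, and place a
Scherk tower along each circle. Gluing of this kind goes back to
Traizet~\cite{Tra96} and Kapouleas~\cite{Kap97}. The closest earlier work is
that of Kapouleas and Wiygul~\cite{KW22,KW23}, who desingularized the same
three tori symmetrically. Kapouleas has also announced a desingularization
theorem that needs no symmetry~\cite[Theorem~3.1]{Kap11}, and its consequences
for Clifford tori are discussed in~\cite[\S8]{KW22}. That theorem assumes that
there are no Jacobi fields, so in the round sphere it applies only after
symmetries have been imposed. Our three tori carry twelve independent Jacobi
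fields, and only five of them come from motions of the whole configuration.

\medskip

We follow an idea of Chen and Traizet~\cite{CT}, who removed the horizontal
mirror plane from the gluing of saddle towers in flat $3$-tori. They let each
tower slide along its axis and treat its position, the \emph{phase}, as an
unknown. The problem then has two levels. The \emph{horizontal} one concerns
the graph along which the towers are glued. The \emph{vertical} one concerns
the phases, and is governed by exponentially small forces transmitted through
the wings.

In $\Sp^3$ the Hopf fibers play the role of vertical lines. To destroy the
rotations along the fibers as well, we give the towers different periods. This
has two effects.

First, there is no quotient to work in, so we must control deformations of all
frequencies along the towers. We compute how a tower transmits a Jacobi field
from one wing to the others, to first order in its period. Two non-zero
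constants appear. One comes from the offset of the wings, which also enters the
work of Chen and Traizet, and the other is a line tension. Together they
obstruct the seven unwanted Jacobi fields.

Second, the formula of~\cite{CT} for the vertical force presupposes equal
periods and is no longer available. We use instead that the vertical forces
form the gradient of a function on the torus of phases. This is the variational
form of the Lyapunov--Schmidt method, see~\cite{AM}. A circle of phases for a
single Scherk tower also occurs in the work of Foscolo and Trinca~\cite{FT}.

\medskip

Sections~\ref{sec:first} to~\ref{sec:closer} collect what we need about
Scherk's tower and the three tori. The main result is stated in
Section~\ref{sec:main}, and Theorem~\ref{thm:intro} is deduced from it in
Section~\ref{sec:examples}. The construction occupies
Section~\ref{sec:construction}. Three lemmas are proved in the appendices.

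\section{First look at Scherk's tower}\label{sec:first}

Scherk's orthogonal tower $\cS\subset\R^3$ and its unit normal are given by
\begin{equation}\label{eq:scherk}
 \sin z=\sinh x\,\sinh y,\qquad
 N=\Big(\tanh y,\ \tanh x,\ \frac{-\cos z}{\cosh x\cosh y}\Big).
\end{equation}
It is invariant under the group $\Gamma$ generated by
\begin{gather*}
 \tau(x,y,z)=(x,y,z+2\pi),\qquad \sigma(x,y,z)=(-y,x,z+\pi),\\
 \iota(x,y,z)=(x,-y,-z),
\end{gather*}
and also under the mirror $x\leftrightarrow y$. The quotient $\cS/\tau$ is a
sphere with four punctures.

Let $s=\max(|x|,|y|)$. The part $s\ge2$ of $\cS$ consists of four \emph{wings},
labelled by $h\in\Z/4$. Wing $h$ is a graph over the vertical half-plane with
direction $h\pi/2$, and the graph function is $O(e^{-s})$ with all its
derivatives. We use $(s,z)$ as coordinates on the wings. Let $\nu_h$ be the
unit normal of the half-plane that points counterclockwise.

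Functions on surfaces may be complex valued. We identify a function $u$ with
the normal field $uN$, and isometries act on normal fields by pull-back. On
wing $h$ we write $u_h=\pm u$, with the sign for which $\pm N$ is asymptotic to
$\nu_h$. The Jacobi operator of any surface is denoted by $L$.

Integrals on $\cS$ are taken over one period. If $F$ is periodic and tends
exponentially to the same constant $F_\infty$ on the four wings, we set
\[
 \int^*F=\lim_{R\to\infty}\Big(\int_{s\le R}F-8\pi R\,F_\infty\Big).
\]
The following positive number will appear throughout:
\[
 m=\int N_3^2.
\]

\section{The graph and its Hopf lift}\label{sec:graph}

\subsection{Three Clifford tori}

View $\Sp^3$ in $\C^2$. The Hopf action is $R_a(\zeta)=e^{\ii a}\zeta$. Its
generator is denoted by $\xi$, and its quotient map is
\[
 (\zeta_1,\zeta_2)\mapsto
 \big(2\bar\zeta_1\zeta_2,\ |\zeta_1|^2-|\zeta_2|^2\big)\in\Sp^2\subset\C\times\R.
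\]
The three coordinate great circles of $\Sp^2$ form a graph with twelve edges and
a set $\gV$ of six vertices. Their preimages are Clifford tori $T_1,T_2,T_3$.
The union $T$ of these tori consists of six great circles $C_v$, $v\in\gV$, and
twelve annuli.

Near the circle $\zeta_2=0$ we use the coordinates $w=re^{\ii\vartheta}$ and
$t\in\R/2\pi\Z$ defined by
\[
 (\zeta_1,\zeta_2)=e^{\ii t}(\cos r,\ e^{\ii\vartheta}\sin r).
\]
Then $\xi=\partial_t$, and the round metric is
\begin{equation}\label{eq:metric}
 dr^2+dt^2+\sin^2r\,(d\vartheta^2+2\,d\vartheta\,dt).
\end{equation}
It is smooth in $(w,t)$ and Euclidean at $w=0$. It is invariant under rotations
of $w$, translations of $t$, and $(w,t)\mapsto(\bar w,-t)$. We transport these
coordinates to each $C_v$ by an element of $SU(2)$ that preserves $T$.

The four annuli at $C_v$ are given by $\vartheta=h\pi/2$, $0<r<\pi/4$. We again
write $\nu_h$ for their counterclockwise unit normals. The induced metric is
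$dr^2+dt^2$ and the Jacobi operator is $\partial_r^2+\partial_t^2+4$. The
coordinates attached to the two ends of an annulus are related by $r'=\pi/4-r$
and $t'=t+\text{const}$.

\begin{lemma}\label{lem:stabilizer}
An element of $O(4)$ that preserves each circle $C_v$ is a Hopf rotation $R_a$.
A Killing field tangent to an open piece of each $T_i$ is a multiple of $\xi$.
\end{lemma}

\begin{proof}
The circles span the complex lines $\zeta_1=0$, $\zeta_2=0$,
$\zeta_2=\pm\zeta_1$ and $\zeta_2=\pm\ii\zeta_1$. Preserving the first two
means that the map is $(A,B)\in O(2)\times O(2)$. The others give $A=B$ and
$A\ii=\ii A$. A Killing field as in the statement is tangent to each $T_i$
everywhere, by analyticity, so its flow preserves each $C_v$.
\end{proof}

\subsection{Killing fields}

A complex vector field $Y$ has \emph{frequency} $k$ if $R_a^*Y=e^{\ii ka}Y$.
The Killing fields of frequency $0$ are those of $\mathfrak u(2)$. They project
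onto the infinitesimal rotations of $\Sp^2$. For $c\in\C$ consider the real
Killing fields
\[
 A_c=(-\bar c\zeta_2,\ c\zeta_1),\qquad B_c=(-c\bar\zeta_2,\ c\bar\zeta_1).
\]
In the complexified tangent bundle put $Y_0=A_1+\ii A_\ii$ and
$Y_2=B_1+\ii B_\ii$. Differentiating $\zeta_2/\zeta_1=e^{\ii\vartheta}\tan r$
and $t=\arg\zeta_1$ gives, with $w=w_1+\ii w_2$,
\begin{equation}\label{eq:killing}
\begin{aligned}
 Y_0&=\partial_{w_1}+\ii\partial_{w_2}+\ii w\,\partial_t+O(r^2),\\
 Y_2&=e^{2\ii t}\big(\partial_{w_1}+\ii\partial_{w_2}-\ii w\,\partial_t+O(r^2)\big),
\end{aligned}
\end{equation}
where the remainders are smooth and independent of $t$. By a dimension count,
$Y_2$ and $\bar Y_2$ span the Killing fields of frequency $2$ and $-2$
respectively.

\subsection{Horizontal rigidity}

\begin{definition}
An \emph{edge field} of frequency $k\in\Z$ is a choice, on each of the twelve
annuli, of a Jacobi field $f(r)e^{\ii kt}$. Thus
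\begin{equation}\label{eq:ode}
 f''=(k^2-4)f.
\end{equation}
At a vertex $v$, we write the $\nu_h$-component of the field on annulus $h$ as
\[
 \sum_{j\in\{0,1,2,-1\}}\ii^{jh}f_{v,j}(r)\,e^{\ii kt}.
\]
The numbers $\alpha_{v,j}=f_{v,j}(0)$ and $\beta_{v,j}=f_{v,j}'(0)$ are the
\emph{data} of the edge field.
\end{definition}

The Wronskian is constant along each edge. So the data of two edge fields of
the same frequency satisfy
\begin{equation}\label{eq:wronskian}
 \sum_{v,j}\big(\beta_{v,j}\,\overline{\alpha'_{v,j}}
 -\alpha_{v,j}\,\overline{\beta'_{v,j}}\big)=0.
\end{equation}
We call an edge field \emph{smooth} if it extends to a smooth normal field on
each torus $T_i$. Since $\nu_{h+2}=-\nu_h$ along $C_v$, this means that
\begin{equation}\label{eq:smooth}
 \alpha_{v,0}=\alpha_{v,2}=\beta_{v,1}=\beta_{v,-1}=0
 \quad\text{for all }v\in\gV.
\end{equation}

Smooth edge fields need not come from a single Killing field. The next lemma
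shows that one quadratic identity, which the towers will supply, is enough to
ensure that they do.

\begin{lemma}\label{lem:horizontal}
Suppose that a smooth edge field of frequency $k$ satisfies
\begin{equation}\label{eq:quadratic}
 \sum_{v\in\gV}\rho_v\Big[2|\beta_{v,2}|^2-\frac m{2\pi}
 \Big(k(k-2)|\alpha_{v,1}|^2+k(k+2)|\alpha_{v,-1}|^2\Big)\Big]=0
\end{equation}
for some positive numbers $\rho_v$. Then it is the normal component of a
complex Killing field of frequency $k$. In particular it vanishes unless
$k\in\{0,\pm2\}$.
\end{lemma}

\begin{proof}
Each $T_i$ is the quotient of the $(r,t)$-plane by $(0,2\pi)$ and $(\pi,\pi)$.
Its Jacobi fields are therefore spanned by $e^{\pm2\ii r}$ and $e^{\pm2\ii t}$.
This settles the case $k\notin\{0,\pm2\}$.

Let $k=0$. Then~\eqref{eq:quadratic} gives $\beta_{v,2}=0$ for all $v$, and we
may assume the field is real. It is induced by infinitesimal motions of the
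three great circles, and $\beta_{v,2}$ is a non-zero multiple of the rate of
change of the angle at $v$. So the poles of the circles remain orthonormal to
first order. Hence they move by one infinitesimal rotation, which lifts to
$\Sp^3$.

Let $k=2$. The functions $f$ are constant, so all $\beta_{v,j}$ vanish,
and~\eqref{eq:quadratic} gives $\alpha_{v,-1}=0$. By~\eqref{eq:killing}, the
$\nu_h$-component of $Y_2$ along any $C_v$ is a non-zero constant times
$\ii^he^{2\ii t}$. So on $T_i$ our field is $c_i$ times the normal component of
$Y_2$, for some $c_i\in\C$. If $C_v\subset T_i\cap T_l$, then $\alpha_{v,-1}$
is a non-zero multiple of $c_i-c_l$. Hence $c_1=c_2=c_3$. The case $k=-2$
follows by conjugation.
\end{proof}

\section{Closer look at Scherk's tower}\label{sec:closer}

\subsection{Rigidity}

\begin{lemma}\label{lem:rigid}
Let $u$ be a Jacobi field on $\cS$ such that $du$ decays exponentially in $s$
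and $u\circ\tau=\omega u$ for a constant $\omega$ with $|\omega|=1$. Then $u$
is a linear combination of $N_1,N_2,N_3$. In particular $u=0$ if $\omega\ne1$.
\end{lemma}

For $\omega=1$ this is classical, see~\cite{MR}. A proof of the general case is
included in Appendix~\ref{app:rigid}. It cuts the tower into hemispheres, in
the spirit of~\cite{MR,KW20}.

\subsection{Shape of wings}

Rotation about the axis gives the Jacobi field $\Omega=xN_2-yN_1$, and
$\Omega_h-s$ decays exponentially. Dilation gives the Jacobi field $W+zN_3$,
where $W=xN_1+yN_2$ is periodic and decays exponentially. Hence
\begin{equation}\label{eq:W}
 LW=-2\,\nabla z\cdot\nabla N_3.
\end{equation}

A periodic field $u$ has \emph{type} $j$ if $\sigma^*u=\ii^ju$. The fields
$N_3$, $\Omega$, $W$ have type $0$, and $N_1\pm\ii N_2$ has type $\pm1$.

\begin{lemma}\label{lem:linear}
Let $u$ be a periodic Jacobi field of type $j$ such that
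$u_h-\ii^{jh}(a+bs)$ decays exponentially in $C^1$.
\begin{enumerate}
 \item If $j=0$, then $u\in b\,\Omega+\C N_3$, and $a=0$.
 \item If $j=\pm1$, then $u\in\C(N_1\pm\ii N_2)$, and $b=0$.
 \item If $j=2$, then $a=-2b$, and $u=0$ if $b=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$ apply Lemma~\ref{lem:rigid} to $u-b\Omega$. For $j=\pm1$, Green's
identity for $u$ and $N_1\mp\ii N_2$ gives $b=0$, and Lemma~\ref{lem:rigid}
applies to $u$.

For $j=2$ put $X=(x+y)/\sqrt2$ and $Y=(y-x)/\sqrt2$. Then $\cS$ is the member
$\psi=\pi/4$ of Scherk's family
\[
 \cos^2\psi\,\cosh\frac X{\cos\psi}-\sin^2\psi\,\cosh\frac Y{\sin\psi}=\sin z.
\]
The wing in the quadrant $X,Y>0$ is asymptotic to the plane
\[
 Y\cos\psi-X\sin\psi=-\sin2\psi\,\log\tan\psi.
\]
This is the offset recorded in~\cite[\S5.3.1]{CT}. The other wings are mirror
images of this one. Differentiate at $\psi=\pi/4$ and take the component of
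type $2$. Up to sign, we obtain a Jacobi field $\Theta$ for which
$\Theta_h-(-1)^h(s-2)$ decays exponentially. By Lemma~\ref{lem:rigid},
$u-b\Theta$ is a combination of $N_1,N_2,N_3$. It has type $2$, so it vanishes.
\end{proof}

\subsection{Line tension}

Define
\begin{equation}\label{eq:Ginfty}
 G_\infty=-2|\nabla z|^2(N_1+\ii N_2)+4\,\nabla z\cdot\nabla\big((x+\ii y)N_3\big).
\end{equation}
The following integrals measure the response of the tower to slow stretching
and slow bending. They are computed in Appendix~\ref{app:integrals}.

\begin{lemma}\label{lem:integrals}
We have $\int\Omega\,\nabla z\cdot\nabla N_3=0$, and
\[
 \int\big(2W\,\nabla z\cdot\nabla N_3-N_3^2|\nabla z|^2\big)=2m,
 \qquad
 \int^*(N_1+\ii N_2)\,\overline{G_\infty}=8m.
\]
\end{lemma}

\section{Main result}\label{sec:main}

Fix $\Lambda\ge1$. A \emph{configuration} is a family $p=(p_v)_{v\in\gV}$ of six
positive integers with $\max p_v\le\Lambda\min p_v$. The tower along $C_v$ will
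have $p_v$ periods.

\begin{theorem}\label{thm:main}
There is $p_0=p_0(\Lambda)$ such that every configuration with $\min p_v\ge p_0$
gives rise to a closed connected embedded minimal surface
$\Sigma_p\subset\Sp^3$ with the following properties.
\begin{enumerate}
 \item The genus of $\Sigma_p$ is $1+\sum_vp_v$. As $\min p_v\to\infty$, the
 surface converges to $T$ in the Hausdorff distance, and smoothly with
 multiplicity one away from the circles $C_v$.
 \item If $\Sigma_p$ and $\Sigma_{p'}$ are congruent, then $p'$ is a
 permutation of $p$.
 \item If the $p_v$ are pairwise distinct and $d=\gcd(p_v)_{v\in\gV}$, then the
 symmetry group of $\Sigma_p$ is the cyclic group generated by $R_{2\pi/d}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof uses compactness, so it gives no value for $p_0$ or $g_0$. We do not
know the least genus of a surface without symmetry.
\end{remark}

\section{Examples}\label{sec:examples}

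\begin{example}[Proof of Theorem~\ref{thm:intro}]
Take $\Lambda=2$ and $n=g-1$. The configurations with sum $n$ are the lattice
points in the $n$-th dilate of a fixed $5$-dimensional polytope. Their number
is $P(n)=Vn^5+O(n^4)$ with $V>0$, and they all satisfy $\min p_v\ge n/11$.
Only $O(n^4)$ of them have a repeated entry. The number with $d>1$ is at most
\[
 \sum_{q\mid n,\ q\ge2}P(n/q)\le Vn^5\sum_{q\ge2}q^{-5}+O(n^4)
 \le\tfrac12Vn^5+O(n^4).
\]
For large $n$, at least $Vn^5/3$ configurations remain. By
Theorem~\ref{thm:main} they give surfaces of genus $g$ with trivial symmetry
group, and each congruence class occurs at most $6!$ times.\qed
\end{example}

\begin{example}
Multiply these configurations by an integer $d\ge2$. We see that every finite
subgroup of the Hopf circle is the full symmetry group of infinitely many
closed embedded minimal surfaces.\qed
\end{example}

\section{Construction}\label{sec:construction}

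We now prove Theorem~\ref{thm:main}. Put $\varepsilon_v=1/p_v$. When one tower
is considered, $\varepsilon$ stands for its own $\varepsilon_v$. Otherwise
$\varepsilon=\max\varepsilon_v$. These numbers agree up to the factor $\Lambda$.

A quantity is \emph{moderate} if it is $O(\varepsilon^{-A})$ for some $A$, and
\emph{negligible} if it is $O(\varepsilon^A)$ for every $A$. We write
$a\approx b$ if $a-b$ is negligible. Sections~\ref{ssec:transmission}
and~\ref{ssec:linear} deal with sequences along which $\varepsilon\to0$. We omit
the index and pass to subsequences freely. In particular, we may assume that a
given non-negative quantity is either negligible or bounded below by a fixed
power of $\varepsilon$. In the second case we call it \emph{visible}.

\subsection{Placing the towers}

Near $C_v$ introduce the scaled coordinates $x+\ii y=w/\varepsilon$ and
$z=t/\varepsilon$. Let $g_\varepsilon$ be the round metric multiplied by
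$\varepsilon^{-2}$. Its coefficients are those of~\eqref{eq:metric} at
$w=\varepsilon(x+\ii y)$, and $\Gamma$ acts by isometries. The two tori through
$C_v$ become the planes $x=0$ and $y=0$. On them $r=\varepsilon s$.

\begin{proposition}\label{prop:tower}
For small $\varepsilon$ there is a $\Gamma$-invariant embedded surface
$S_\varepsilon$ in the region $r\le\pi/5$ such that, in the scaled coordinates:
\begin{enumerate}
 \item $S_\varepsilon$ contains the origin, and converges to $\cS$ smoothly on
 compact sets;
 \item for $s\ge2$ it consists of four graphs over the half-planes, whose graph
 functions are $O(e^{-s/2})$ with all derivatives, uniformly in $\varepsilon$,
 and vanish for $s\ge2\varepsilon^{-1/2}$;
 \item its mean curvature for $g_\varepsilon$ is negligible in every $C^l$ norm.
\end{enumerate}
\end{proposition}

\begin{proof}
Using a radial cutoff, interpolate between $g_\varepsilon$ on
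$|x+\ii y|\le3\varepsilon^{-1/2}$ and the Euclidean metric on
$|x+\ii y|\ge4\varepsilon^{-1/2}$. The resulting metrics $\tilde g_\varepsilon$
tend to the Euclidean one in every $C^l(\R^3)$. They are invariant under
$\Gamma$ and under vertical translations. Each point of the plane $y=0$ is
fixed by a conjugate of $\iota$ that preserves this plane and reverses its
normal. So this plane is minimal for $\tilde g_\varepsilon$, and so is the plane
$x=0$.

Let $E^l$ be the space of $\Gamma$-invariant normal fields on $\cS$ whose
$C^{l,1/2}$ norms on unit balls are $O(e^{-s/2})$. For small $u\in E^2$, let
$H_\varepsilon(u)$ be the mean curvature, for $\tilde g_\varepsilon$, of the
Euclidean normal graph of $u$. Because the asymptotic planes are minimal,
$H_\varepsilon$ maps into $E^0$. It converges to the Euclidean operator $H_0$
in the $C^1$ sense near $u=0$.

The derivative of $H_0$ at $0$ is $L\colon E^2\to E^0$. On the wings, $L$ is
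asymptotic to $\partial_s^2+\partial_z^2$ and invariant fields are odd in $z$.
So there is no indicial root in $(-1,1)$. An elliptic operator on a manifold
with cylindrical ends is Fredholm, with constant index, for exponential weights
between consecutive indicial roots~\cite{LM}. Since $L$ is symmetric, the index
is zero here. By Lemma~\ref{lem:rigid} the kernel consists of translations, and
no non-zero translation is $\Gamma$-invariant. So $L$ is invertible.

The Implicit Function Theorem gives $u_\varepsilon\to0$ in $E^2$ with
$H_\varepsilon(u_\varepsilon)=0$. Invariance under $\iota$ forces
$u_\varepsilon(0)=0$. Interior estimates control the higher derivatives. Finally
write the wings as graphs over the half-planes, and cut off the graph functions
between $s=\varepsilon^{-1/2}$ and $s=2\varepsilon^{-1/2}$. This creates mean
curvature of size $O(\exp(-\varepsilon^{-1/2}/2))$.
\end{proof}

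Let $\phi=(\phi_v)\in(\R/2\pi\Z)^{\gV}$ be a choice of \emph{phases}. Define
$M_\phi$ by replacing, for each $v$, the part $r\le\pi/5$ of $T$ with
$R_{\phi_v}(S_{\varepsilon_v})$. The pieces fit together, because each coincides
with $T$ for $r\ge2\sqrt{\varepsilon_v}$. So $M_\phi$ is a closed connected
embedded surface with negligible mean curvature. After scaling by
$1/\varepsilon$, it has uniformly bounded geometry and a tubular neighborhood of
uniform width. Each period of a tower has Euler characteristic $-2$, so
$M_\phi$ has genus $1+\sum p_v$.

The normal component $Y^\perp$ of a Killing field satisfies $LY^\perp\approx0$.
Indeed, $LY^\perp$ is, up to sign, the derivative of the mean curvature along
the tangential part of $Y$. Since $\xi$ is tangent to $T$, its normal component
is a sum of six functions $J_v$ with disjoint supports, one on each tower. The
function $J_v$ is the normal velocity of $M_\phi$ when $\phi_v$ varies.

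Fix a complement $\mathfrak m$ of $\R\xi$ in $\mathfrak{so}(4)$, and a basis of
$\mathfrak m$. Let $\kappa_1,\dots,\kappa_{11}$ be the six functions $J_v$ and
the normal components of the five basis fields. Let $\cK$ be their span. Then
$L\kappa_a\approx0$. Moreover, the $L^2$ Gram matrix of the $\kappa_a$ has a
moderate inverse. To see this, note that on the annuli the $J_v$ vanish away
from the towers, while the other five functions are independent there by
Lemma~\ref{lem:stabilizer}, and that $J_v$ converges to $N_3$ after scaling.

\subsection{Transmission through a tower}\label{ssec:transmission}

In this subsection we work on one tower $S_\varepsilon$, with the metric
$g_\varepsilon$. A field $u$ has \emph{type} $(k,j)$ if, with
$\theta=k\varepsilon$,
\[
 \tau^*u=e^{2\pi\ii\theta}u,\qquad \sigma^*u=\ii^je^{\pi\ii\theta}u.
\]
For $-p_v/2<k\le p_v/2$ and $j\in\Z/4$, these are the $4p_v$ characters of the
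finite abelian group that $\tau$ and $\sigma$ generate in $O(4)$. A change of
phase commutes with this group, so the results below hold for every phase.

Estimates for $Lu$ are understood in $C^{0,1/2}$ on unit balls. The next lemma
is proved in Appendix~\ref{app:wing}.

\begin{lemma}\label{lem:wing}
Let $u$ have type $(k,j)$. Let $\sup|u|$ and $\mu\ge0$ be moderate.
\begin{enumerate}
 \item Assume $\theta\to0$, $|u|\le\mu e^{s/8}$ and
 $Lu\approx O(\mu e^{-s/2})$. Then there is a solution $f$ of~\eqref{eq:ode}
 with $|f(0)|+\varepsilon|f'(0)|\approx O(\mu)$ such that
 \[
  u_h\approx\ii^{jh}f(\varepsilon s)\,e^{\ii\theta z}+O(\mu e^{-3s/8})
  \quad\text{in $C^2$, for }r\le\pi/6.
 \]
 \item Assume $\theta\to\theta_\infty$ with $0<|\theta_\infty|\le1/2$, and put
 $\delta=|\theta_\infty|/4$. If $|u|\le\mu e^{\delta s}$ and $Lu\approx0$, then
 $u\approx O(\mu e^{-\delta s})$ in $C^2$, for $r\le\pi/6$.
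\end{enumerate}
\end{lemma}

Write $\|u\|=\sup e^{-s/8}|u|$. Suppose that $\mu$ is visible in case~(1). By
Schauder estimates, $u/\mu$ converges in $C^2_{\rm loc}$, along a subsequence, to
a periodic field $u_\infty$ of type $j$ on $\cS$. We have
\begin{equation}\label{eq:limit}
 (u_\infty)_h=\ii^{jh}(a+bs)+O(e^{-3s/8}),\qquad
 (a,b)=\lim\mu^{-1}\big(f(0),\varepsilon f'(0)\big).
\end{equation}
Since $|f(\varepsilon s)|\le C\mu(1+s)e^{s/16}$ and $u$ is moderate,
$e^{-s/8}|u|/\mu$ is uniformly small for large $s$. Hence nothing is lost in the
limit: $\|u_\infty\|=\lim\|u\|/\mu$.

\begin{proposition}\label{prop:transmission}
Let $u$ be a moderate field of type $(k,j)$ with $Lu\approx0$. The following
hold along a subsequence.
\begin{enumerate}
 \item If $\theta\to\theta_\infty$ with $0<|\theta_\infty|\le1/2$, then
 $u\approx0$ for $r\le\pi/6$.
 \item If $\theta\to0$, there is a solution $f$ of~\eqref{eq:ode} such that
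 $u_h\approx\ii^{jh}f(r)e^{\ii kt}$ for $\pi/12\le r\le\pi/6$. The numbers
 $\alpha=f(0)$ and $\beta=f'(0)$ satisfy
 \begin{equation}\label{eq:transmission}
 \begin{aligned}
  \alpha&\approx o(1)\,\varepsilon\beta &&\text{if } j=0,\\
  \alpha&\approx-(2+o(1))\,\varepsilon\beta &&\text{if } j=2,\\
  \beta&\approx-\Big(\frac m{2\pi}+o(1)\Big)\,\varepsilon\,k(k\mp2)\,\alpha
   &&\text{if } j=\pm1.
 \end{aligned}
 \end{equation}
 \item If in {\rm(2)} the function $f$ is negligible in $C^1[0,\pi/6]$, then
 $u\approx0$ for $r\le\pi/6$, except when $(k,j)=(0,0)$. In that case
 $u\approx cJ_v$ there, with a moderate constant $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $\mu=\sup e^{-\delta s}|u|$. If $\mu$ were visible,
Lemma~\ref{lem:wing}(2) would make $u/\mu$ converge to a non-zero exponentially
decaying Jacobi field with multiplier $e^{2\pi\ii\theta_\infty}\ne1$. This
contradicts Lemma~\ref{lem:rigid}. So $\mu$ is negligible, and
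Lemma~\ref{lem:wing}(2) gives the claim.

Now let $\theta\to0$. We will use that, for real $\eta$ and any function $K$,
\begin{equation}\label{eq:product}
 L(e^{\ii\eta z}K)=e^{\ii\eta z}\Big(LK+\eta\big(\ii K\Delta z
 +2\ii\,\nabla z\cdot\nabla K-\eta|\nabla z|^2K\big)\Big).
\end{equation}
For each $j$ we choose a number $\mu$ and take $f$ from
Lemma~\ref{lem:wing}(1). If $\mu$ is negligible, so are $\alpha$ and $\beta$,
and (2) and (3) follow at once from that lemma. If $\mu$ is visible, we
prove~\eqref{eq:transmission} and show that $(a,b)\ne0$ in~\eqref{eq:limit}.
Then $f$ is not negligible and (3) is vacuous.

\smallskip
\emph{Type $2$.} Take $\mu=\|u\|$. The limit $u_\infty$ is a non-zero Jacobi
field. Lemma~\ref{lem:linear} gives $b\ne0$ and $a=-2b$, as required.

\smallskip
\emph{Type $0$.} Write $J=J_v$. It converges to $N_3$, and is $O(e^{-s/2})$ with
its derivatives. Since $N_3(0)\ne0$, we can write
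\[
 u=c\,e^{\ii\theta z}J+\tilde u,\qquad \tilde u(0)=0,
\]
with $c$ moderate. By~\eqref{eq:product},
\[
 L(e^{\ii\theta z}J)\approx\theta e^{\ii\theta z}Z,\qquad
 Z=\ii J\Delta z+2\ii\,\nabla z\cdot\nabla J-\theta|\nabla z|^2J=O(e^{-s/2}).
\]
We apply Lemma~\ref{lem:wing}(1) to $\tilde u$ with $\mu=\|\tilde u\|+|c\theta|$.
Note that $u=\tilde u$ for $r\ge\pi/12$. Also $|c|\le\mu/\varepsilon$ if
$k\ne0$, which gives (3) when $\mu$ is negligible.

Let $\mu$ be visible, let $u_\infty=\lim\tilde u/\mu$ and let
$c'=\lim c\theta/\mu$. Then
\[
 \|u_\infty\|+|c'|=1,\qquad Lu_\infty=-2\ii c'\,\nabla z\cdot\nabla N_3.
\]
By~\eqref{eq:W}, $u_\infty-\ii c'W$ is a Jacobi field. It vanishes at the origin,
so Lemma~\ref{lem:linear} gives $u_\infty=\ii c'W+b\,\Omega$ and $a=0$.

It remains to show that $c'=0$, for then $b\neq0$. This is clear if $k=0$.
Otherwise $|\theta|\ge\varepsilon$. Since $J$ has compact support modulo $\tau$,
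Green's identity for $u$ and $e^{-\ii\theta z}J$ over one period gives
\[
 c\int J\bar Z+\int\tilde u\,e^{-\ii\theta z}\bar Z\approx0.
\]
The function $J^2\Delta z+2J\,\nabla z\cdot\nabla J$ is a divergence, so
$\int J\bar Z=-\theta\int|\nabla z|^2J^2$. Divide by $\mu$. By dominated
convergence and Lemma~\ref{lem:integrals},
\[
 0=-c'\int N_3^2|\nabla z|^2
 -2\ii\int(\ii c'W+b\,\Omega)\,\nabla z\cdot\nabla N_3=2mc'.
\]

\smallskip
\emph{Type $\pm1$.} Conjugation exchanges the types $(k,1)$ and $(-k,-1)$, so
let $j=1$. Take $\mu=\|u\|$. By Lemma~\ref{lem:linear},
\[
 u_\infty=-\ii a\,(N_1+\ii N_2),\qquad a\ne0.
\]
We compute $\beta$ by testing $u$ against a combination of two Killing fields.

Let $K_0$ and $K_2$ be the normal components of $Y_0$ and $Y_2$, measured in the
round metric. They have types $(0,1)$ and $(2,1)$. Define $P$ by
$K_2=e^{2\ii\varepsilon z}(K_0+\varepsilon P)$. By~\eqref{eq:killing}, $P$ and
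its derivatives are $O(1+s)$, and
\[
 K_0\to N_1+\ii N_2,\qquad P\to-2\ii(x+\ii y)N_3
\]
smoothly on compact sets. The field
\[
 U=\Big(1-\frac k2\Big)e^{\ii\theta z}K_0
 +\frac k2\,e^{\ii(\theta-2\varepsilon)z}K_2
\]
has type $(k,1)$. By~\eqref{eq:product},
\begin{gather*}
 LU\approx\tfrac12k(k-2)\,\varepsilon^2e^{\ii\theta z}G,\\
 G=-2|\nabla z|^2K_0+2\ii\,\nabla z\cdot\nabla P+\ii P\Delta z
 -(\theta+2\varepsilon)|\nabla z|^2P.
\end{gather*}
On compact sets, $G$ converges to the function $G_\infty$ of~\eqref{eq:Ginfty}.

Define $U^\flat$ and $G^\flat$ in the same way on the four half-planes
$s\ge0$, and put $u^\flat_h=\ii^hf(\varepsilon s)e^{\ii\theta z}$. At $s=0$ we
have $U^\flat_h=\ii^{h+1}e^{\ii\theta z}$ by~\eqref{eq:killing}, and
$\partial_sU_h^\flat=0$ by~\eqref{eq:smooth}. Apply Green's identity to
$(u,\bar U)$ on $S_\varepsilon$ and to $(u^\flat,\bar U^\flat)$ on the
half-planes, over one period of the region $s\le3\varepsilon^{-1/2}$. The outer
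boundary terms agree up to a negligible error. On subtracting, only the terms
at $s=0$ remain:
\[
 8\pi\ii\,\varepsilon\beta\approx\tfrac12k(k-2)\,\varepsilon^2
 \Big(\int u\,e^{-\ii\theta z}\bar G-\int u^\flat e^{-\ii\theta z}\bar G^\flat\Big).
\]
By Proposition~\ref{prop:tower}(2) and Lemma~\ref{lem:wing}, the two integrands,
with their area elements, differ on the wings by $O(\mu e^{-s/8})$ plus a
negligible term. So the bracket, divided by $\mu$, tends to
\[
 \int^*u_\infty\overline{G_\infty}=-8\ii am.
\]
Since $\alpha/\mu\to a\ne0$, this is the last line of~\eqref{eq:transmission}.
\end{proof}

\subsection{Solving the linear problem}\label{ssec:linear}

From now on we use the round metric. Rescaling changes norms only by moderate
factors.

\begin{proposition}\label{prop:linear}
There is $A=A(\Lambda)$ such that, for $\varepsilon$ small, for all phases
$\phi$, and for all functions $u$ on $M_\phi$ that are $L^2$-orthogonal to $\cK$,
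\[
 \|u\|_{C^{2,1/2}}\le\varepsilon^{-A}\|Lu\|_{C^{0,1/2}}.
\]
\end{proposition}

\begin{proof}
Schauder estimates hold with moderate constants. So if the statement fails,
there is a sequence of configurations, phases and functions $u\perp\cK$ with
\[
 \varepsilon\to0,\qquad \sup|u|=1,\qquad Lu\approx0.
\]
We may assume that $\varepsilon_v/\varepsilon\to\rho_v>0$. On the region
$r\le\pi/5$ around $C_v$, decompose $u$ into its components $u_{v,k,j}$ of type
$(k,j)$. They are averages of $u$ over a group of isometries. Hence they are
bounded by $1$ and satisfy $Lu_{v,k,j}\approx0$, uniformly in $k$. The smaller
regions $r\le\pi/6$ cover $M_\phi$, and all conclusions below refer to them.

Consider any sequence of frequencies $k$. If $k\varepsilon_v$ has a non-zero
limit, then $u_{v,k,j}\approx0$ by Proposition~\ref{prop:transmission}(1).
Otherwise we may assume that $k\varepsilon_v\to0$ for all $v$, and
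Proposition~\ref{prop:transmission}(2) gives functions $f_{v,j}$. On the middle
part $\pi/12\le r\le\pi/6$ of annulus $h$ at $v$, the $k$-th Fourier coefficient
of $u_h$ is $\approx\sum_j\ii^{jh}f_{v,j}$. This coefficient can be computed from
either end of the annulus, and the two results must agree.

\smallskip
\emph{The case $|k|\to\infty$.} Put $\lambda=\sqrt{k^2-4}$ and write
$f_{v,j}=c_+e^{\lambda r}+c_-e^{-\lambda r}$, so that
$2c_\pm=\alpha\pm\beta/\lambda$. Since $k\varepsilon\to0$,
\eqref{eq:transmission} shows that one of $\alpha$ and $\beta/\lambda$ is $o(1)$
times the other, up to a negligible error. Thus $|c_-|\le2|c_+|$, and hence
\[
 |f_{v,j}(\pi/12)|\le\tfrac12|f_{v,j}(\pi/6)|,
\]
both up to negligible errors. But the circle $r=\pi/12$ seen from one end of an
annulus is the circle $r=\pi/6$ seen from the other end. Therefore
\[
 \sum_{v,j}|f_{v,j}(\pi/12)|^2\approx\sum_{v,j}|f_{v,j}(\pi/6)|^2.
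\]
So every $f_{v,j}(\pi/6)$ is negligible, and then so are $c_+e^{\lambda\pi/6}$
and $c_-$. Proposition~\ref{prop:transmission}(3) gives $u_{v,k,j}\approx0$.

\smallskip
\emph{The case of constant $k$.} Up to a negligible error, the vector
$D=(\alpha_{v,j},\beta_{v,j})$ is the data of an edge field. Subtract from $u$
the normal component of a moderate complex Killing field of frequency $k$, and
apply Proposition~\ref{prop:transmission} again. In this way we may assume that
$D$ is orthogonal, up to a negligible error, to the data of all such Killing
fields.

Suppose that $|D|$ is visible. Then $D/|D|$ converges to the data
$D'=(\alpha'_{v,j},\beta'_{v,j})$ of a non-zero edge field, which is orthogonal
to the data of the Killing fields. By~\eqref{eq:transmission}, $D'$
satisfies~\eqref{eq:smooth}. So~\eqref{eq:wronskian} reads
\[
 \sum_v\Big(\beta_{v,1}\overline{\alpha'_{v,1}}
 +\beta_{v,-1}\overline{\alpha'_{v,-1}}
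 -\alpha_{v,0}\overline{\beta'_{v,0}}
 -\alpha_{v,2}\overline{\beta'_{v,2}}\Big)\approx0.
\]
Insert~\eqref{eq:transmission}, divide by $\varepsilon|D|$ and pass to the
limit. We find that $D'$ satisfies~\eqref{eq:quadratic}. By
Lemma~\ref{lem:horizontal} it is the data of a Killing field, a contradiction.

So $D\approx0$. By Proposition~\ref{prop:transmission}(3), the six original
functions $\sum_ju_{v,k,j}$ are, up to negligible errors, the restrictions of a
single element of $\cK\otimes\C$. This element is zero unless $k\in\{0,\pm2\}$.

\smallskip
\emph{Conclusion.} Apply the above to $k=0$, to $k=\pm2$, and to the sequence of
frequencies outside $\{0,\pm2\}$ that carries the largest component. There are
$O(1/\varepsilon)$ components in all. So $u\approx\kappa$ for some
$\kappa\in\cK\otimes\C$. Since $u\perp\cK$, the $L^2$ norm of $u$ is
negligible. This is impossible, because $\sup|u|=1$ and the gradient of $u$ is
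moderate.
\end{proof}

\subsection{Solving the equation up to forces}

Choose Hopf-invariant cutoff functions $\chi_v$ on $\Sp^3$ with disjoint
supports, with $\chi_v=1$ on a fixed neighborhood of $C_v$. For $\phi$ in a
bounded subset of $\R^{\gV}$, the Hopf flow for the time $\sum\phi_v\chi_v$ maps
$M_0$ onto $M_\phi$. We use it to identify functions on these surfaces. This map
is the restriction of an isometry near each tower, and it preserves the tori.
So the mean curvature of $M_\phi$, as a function on $M_0$, is independent of
$\phi$.

Let $H_\phi(u)$ be the mean curvature of the normal exponential graph of $u$
over $M_\phi$, with the sign for which $DH_\phi(0)=L$.

\begin{proposition}\label{prop:reduction}
There is $B$ such that, for small $\varepsilon$ and every $\phi$, there is a
unique $u_\phi\perp\cK$ with $\|u_\phi\|_{C^{2,1/2}}\le\varepsilon^B$ and
$H_\phi(u_\phi)\in\cK$. It is of class $C^1$ in $\phi$. Both $u_\phi$ and
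$\partial_\phi u_\phi$ are negligible in $C^{2,1/2}$.
\end{proposition}

\begin{proof}
For $u\in C^{2,1/2}$ and $c\in\R^{11}$ put
\[
 F(\phi,u,c)=\Big(H_\phi(u)-\sum_ac_a\kappa_a,\
 \Big(\int_{M_\phi}u\kappa_a\Big)_a\Big).
\]
Its derivative in $(u,c)$ at $0$ is Fredholm of index zero. We bound its
inverse. Suppose that $Lu-\sum c_a\kappa_a=q$ and $\int u\kappa_a=b_a$. Pair the
first equation with the $\kappa_a$. Since $L\kappa_a\approx0$, this bounds $|c|$
by a moderate multiple of $\|q\|$ plus a negligible multiple of $\|u\|$. The
$\cK$-component of $u$ is bounded by a moderate multiple of $|b|$.
Proposition~\ref{prop:linear} bounds the other component. After absorbing the
negligible term, we see that the derivative has a moderate inverse.

The first and second derivatives of $F$ are moderate for
$\|u\|_{C^{2,1/2}}+|c|\le\varepsilon^2$. Moreover $F(\phi,0,0)$ is negligible
and $\partial_\phi F(\phi,0,0)=0$. The contraction principle gives a negligible
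zero $(u_\phi,c_\phi)$ of $F$. It is unique in a ball whose radius is a fixed
power of $\varepsilon$. As $c$ is determined by $u$ with a moderate bound, this
gives the stated uniqueness. At this zero $\partial_\phi F$ is negligible, so
the Implicit Function Theorem gives the claim on $\partial_\phi u_\phi$.
\end{proof}

\subsection{Solving vertical balance}

Let $\Sigma(\phi)$ be the graph of $u_\phi$ and let $\mathcal A(\phi)$ be its
area. By uniqueness, $\Sigma(\phi)$ depends only on the surface $M_\phi$. So
$\mathcal A$ is a $C^1$ function on the torus $(\R/2\pi\Z)^{\gV}$. We call
$\partial\mathcal A/\partial\phi_v$ the \emph{vertical force} on the tower $v$.
The phases are \emph{balanced} if all six forces vanish.

\begin{proposition}\label{prop:balance}
Balanced phases exist. If $\phi$ is balanced and $\varepsilon$ is small, then
$\Sigma(\phi)$ is minimal.
\end{proposition}

\begin{proof}
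A maximum point of $\mathcal A$ is balanced. At balanced phases, the first
variation of area of $\Sigma(\phi)$ vanishes for the six variations
$\partial/\partial\phi_v$. It also vanishes for the five basis fields of
$\mathfrak m$, because they are Killing fields. By
Proposition~\ref{prop:reduction}, the normal velocities of these eleven
variations are functions $\tilde\kappa_a\approx\kappa_a$. The mean curvature is
$\sum_ac_a\kappa_a$, so
\[
 \sum_ac_a\int_{\Sigma(\phi)}\kappa_a\tilde\kappa_b=0,\qquad 1\le b\le11.
\]
The matrix of this system differs negligibly from the Gram matrix of the
$\kappa_a$, whose inverse is moderate. Hence $c=0$.
\end{proof}

\subsection{Geometry and symmetries}

Choose balanced phases $\phi$ and put $\Sigma_p=\Sigma(\phi)$. This surface is
smooth by elliptic regularity. It is the graph of a negligible function over
$M_\phi$, so it is embedded and satisfies Point~(1) of Theorem~\ref{thm:main}.
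To prove the other two points, it suffices to consider sequences with
$\min p_v\to\infty$ and to obtain the conclusion along a subsequence.

Let $\Psi\in O(4)$ map $\Sigma_p$ to $\Sigma_{p'}$. We may assume that $\Psi$
converges. The limit preserves $T$, so it maps each circle $C_v$ to a circle
$C_{v'}$. For fixed small $\delta>0$, the part of $\Sigma_p$ within distance
$\delta$ of $C_v$ is eventually a connected surface with four boundary
components and Euler characteristic $-2p_v$. Its genus is $p_v-1$. The map
$\Psi$ embeds it in the part of $\Sigma_{p'}$ within distance $2\delta$ of
$C_{v'}$. So $p_v\le p'_{v'}$, and $\Psi^{-1}$ gives the reverse inequality.
This proves Point~(2).

Now let the $p_v$ be distinct, and let $\mathcal Z$ be the group generated by
$R_{2\pi/d}$. It preserves $M_\phi$ and $\cK$. By the uniqueness in
Proposition~\ref{prop:reduction}, it preserves $\Sigma_p$. We claim that every
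sequence of symmetries $\Psi$ of $\Sigma_p$ has a subsequence at negligible
distance from $\mathcal Z$.

By the previous argument, the limit of $\Psi$ preserves each $C_v$. So it is a
Hopf rotation, by Lemma~\ref{lem:stabilizer}. Write $\Psi=R_a\exp Y$ with
$Y\in\mathfrak m$ and $Y\to0$. Fix a closed disk inside each annulus of $T$.
Since $\Sigma_p$ is negligibly close to $M_\phi$, the map $\exp Y$ keeps these
disks at negligible distance from $T$. On the other hand, by
Lemma~\ref{lem:stabilizer}, it moves one of their points to distance at least
$c|Y|$ from $T$, with $c>0$ fixed. Hence $Y\approx0$, and $R_a$ maps $M_\phi$
negligibly close to itself.

By Proposition~\ref{prop:tower} and $\Gamma$-invariance, the tower $v$ meets
$C_v$ exactly at the points $t\in\phi_v+\pi\varepsilon_v\Z$, and it does so
uniformly transversally. Therefore $a\approx\pi l_v/p_v$ with $l_v\in\Z$. The
integer $l_v$ is even, because the translation by $\pi$ does not preserve
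$\cS$. Two different fractions $l_v/2p_v$ differ by at least a constant times
$\varepsilon^2$, so these six fractions are equal. In lowest terms, their common
value has a denominator that divides every $p_v$, hence divides $d$. This
proves the claim.

Finally suppose that, along a sequence, $\Sigma_p$ has a symmetry outside
$\mathcal Z$. Composing it with an element of $\mathcal Z$, we obtain a symmetry
different from the identity and negligibly close to it. Some power of this
symmetry is at distance between $\varepsilon^2$ and $2\varepsilon^2$ from the
identity. The other elements of $\mathcal Z$ are at distance at least a constant
times $\varepsilon$ from the identity. So this power contradicts the claim.
Point~(3) follows, and Theorem~\ref{thm:main} is proved.\qed

\appendix

\section{Rigidity of Scherk's tower}\label{app:rigid}

We prove Lemma~\ref{lem:rigid}. By~\eqref{eq:scherk}, the Gauss map sends each
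piece $\cS_l=\cS\cap\{|z-l\pi|\le\pi/2\}$ conformally onto a closed hemisphere
with four boundary points removed. On this hemisphere $u$ belongs to $H^1$ and
solves $\Delta u+2u=0$. Moreover
\[
 Q_l(u):=\int_{\cS_l}\big(|\nabla u|^2-|dN|^2|u|^2\big)
 =\int_{\text{hemisphere}}\big(|\nabla u|^2-2|u|^2\big).
\]
Write $u=u'+u''$, where $u'$ is the average of $u$ under rotations about the
pole. Then $Q_l(u)=Q_l(u')+Q_l(u'')$. The function $u'$ is a rotationally
invariant solution, regular at the pole. So it is a multiple of $N_3$, and
$Q_l(u')=0$. The function $u''$ has mean zero. The first non-zero Neumann
eigenvalue of the hemisphere is $2$, with eigenfunctions $N_1$ and $N_2$. So
$Q_l(u)\ge0$, and equality forces $u$ to be a combination of $N_1,N_2,N_3$ on
$\cS_l$.

Now integrate $\bar uLu=0$ over $\cS_0\cup\cS_1$. The boundary terms at the top
and bottom cancel because $|\omega|=1$, and those on the wings tend to zero.
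Hence $Q_0(u)+Q_1(u)=0$. So $u$ is a combination of $N_1,N_2,N_3$ on $\cS_0$, and
everywhere by analyticity.\qed

\section{Integrals over one period}\label{app:integrals}

We prove Lemma~\ref{lem:integrals}. Under the mirror $x\leftrightarrow y$, the
function $\Omega$ is odd and $\nabla z\cdot\nabla N_3$ is even. This gives the
first identity.

We have $\frac12\Delta(x^2+y^2)=1+N_3^2$, and the flux of
$\frac12\nabla(x^2+y^2)$ through $s=R$ is $8\pi R+o(1)$. So
$\int^*(1+N_3^2)=0$. Since $|\nabla z|^2=1-N_3^2$,
\begin{equation}\label{eq:ren}
 \int^*|\nabla z|^2=-2m.
\end{equation}

Put $I=\int W\,\nabla z\cdot\nabla N_3$ and $m'=\int N_3^2|\nabla z|^2$. Write
$(x_1,x_2)=(x,y)$ and $(D_1,D_2)=(-N_2,N_1)$. Let $*$ denote the rotation
$N\times{}$ of the tangent planes. It anticommutes with the shape operator,
because $\cS$ is minimal. It follows that, for $a=1,2$,
\[
 N_a\nabla N_3-N_3\nabla N_a=*\nabla D_a.
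\]
Also $*\nabla x_a\cdot\nabla z=D_a$ and $\sum x_aD_a=-\Omega$. Therefore
\[
 \sum_{a=1}^2x_a(N_a\nabla N_3-N_3\nabla N_a)\cdot\nabla z
 =\operatorname{div}(\Omega\,{*\nabla z})-|\nabla z|^2.
\]
The flux of $\Omega\,{*\nabla z}$ through $s=R$ is $8\pi R+o(1)$.
By~\eqref{eq:ren}, the right side has integral $2m$. Since
$\sum N_a\nabla x_a=-N_3\nabla z$, the left side equals
\[
 (W\nabla N_3-N_3\nabla W)\cdot\nabla z-N_3^2|\nabla z|^2.
\]
As $z$ is harmonic, its integral is $2I-m'$. So $2I-m'=2m$, which is the second
identity.

The imaginary part of $(N_1+\ii N_2)\overline{G_\infty}$ is odd under the
mirror. Its real part is
\[
 -2|\nabla z|^4+4\sum_{a=1}^2N_a\,\nabla z\cdot\nabla(x_aN_3)
 =-2|\nabla z|^2-2N_3^2|\nabla z|^2+4W\,\nabla z\cdot\nabla N_3.
\]
So the last integral is $4m+2(2I-m')=8m$.\qed

\section{Jacobi fields along a wing}\label{app:wing}

We prove Lemma~\ref{lem:wing}. Let $s_1=\pi/(5\varepsilon)-1$. By
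Proposition~\ref{prop:tower}(2), on a wing the coefficients of $L$ differ from
those of $L^\flat=\partial_s^2+\partial_z^2+4\varepsilon^2$ by $O(e^{-s/2})$. In
both cases of the lemma we have $|u|\le\mu e^{s/8}$. So Schauder estimates give
\[
 L^\flat u_h=q_1+q_2\quad\text{for }3\le s\le s_1,\qquad
 q_1=O(\mu e^{-3s/8}),\quad q_2\approx0.
\]
Expand $u_h$ in the modes $e^{\ii(\theta+n)z}$, $n\in\Z$.

Consider case~(1). The coefficient $F(s)$ of the mode $n=0$ satisfies
$F''-\ell^2F=\hat q_1+\hat q_2$, where $\ell^2=\theta^2-4\varepsilon^2\to0$ and
$\hat q_1,\hat q_2$ are the corresponding coefficients of $q_1,q_2$. A
particular solution for $\hat q_1$ is
\[
 \int_s^{s_1}\frac{\sinh\ell(s'-s)}{\ell}\,\hat q_1(s')\,ds'=O(\mu e^{-3s/8}),
\]
where the kernel is $s'-s$ if $\ell=0$. For $\hat q_2$ there is a negligible
particular solution. If $|k|\le2$ it is given by the same formula, and if
$|k|\ge3$ by convolution with $-e^{-\ell|s|}/2\ell$. What remains of $F$ solves
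the homogeneous equation, so it has the form $\ii^{jh}f(\varepsilon s)$ with $f$
as in~\eqref{eq:ode}. By the symmetry $\sigma$, we may take the same $f$ on all
wings. Its size for $3\le s\le4$ gives the bound on $f(0)$ and
$\varepsilon f'(0)$.

Let $\varrho(s)$ be the $L^2$ norm over one period of the sum of the other
modes. Their frequencies are at least $3/4$ in absolute value, so in the weak
sense
\[
 \varrho''\ge\tfrac14\varrho-C\mu e^{-3s/8}-\gamma
\]
with $\gamma$ a negligible constant. The maximum principle gives
\[
 \varrho(s)\le C'\mu e^{-3s/8}+4\gamma+\varrho(s_1)\,e^{-(s_1-s)/2}.
\]
Since $\varrho(s_1)$ is moderate, the last term is negligible for
$s\le\pi/(6\varepsilon)+1$. Interior estimates turn these bounds into $C^2$
bounds.

In case~(2), all frequencies are eventually at least $3\delta$ in absolute
value. Let $\varrho$ now be the $L^2$ norm of $u_h$ itself. Then
$\varrho''\ge4\delta^2\varrho-C\mu e^{-\delta s}-\gamma$, and we conclude in the
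same way.\qed

\end{document}
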